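\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\euc}{\mathfrak{e}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inc}{\operatorname{inc}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Metrics of Finite Bending:\\ A Nash Embedding Theorem in Sobolev Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the metrics that have an isometric embedding with second derivatives in $L^p$. Let $g$ be a continuous Riemannian metric on a closed manifold of dimension $m$, and let $m\le p<\infty$. For $p>2$, the metric is induced by a $W^{2,p}$ embedding in a Euclidean space if and only if it is of class $W^{1,p}$ and its curvature is in $L^{p/2}$. For $p=m=2$, the case of surfaces with finite bending energy, the same holds with the Hardy space in place of $L^1$. The dimension of the Euclidean space depends only on $m$. In particular, every $C^2$ metric has a $W^{2,p}$ isometric embedding for each finite $p$, and the M\"uller--\v{S}ver\'ak condition on the conformal factor of a $W^{2,2}$ surface is sufficient as well as necessary. The characterization fails for $2\le p<m-1$. The proof alternates Nash's twist with a truncated form of G\"unther's iteration.
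\end{abstract}

\tableofcontents

\section{Introduction}

In the limit of vanishing thickness, an elastic body with a prescribed metric is described by an isometric immersion of its mid-manifold, and its energy is quadratic in the second fundamental form. This was proved for flat plates by Friesecke, James and M\"uller \cite{FJM}, for non-Euclidean plates by Lewicka and Pakzad \cite{LP}, and in all dimensions and codimensions by Kupferman and Solomon \cite{KS}. Such a limit has content only under the \emph{finite bending assumption}, which requires the mid-manifold to have an isometric immersion of class $W^{2,2}$. Kupferman and Solomon ask which metrics satisfy this assumption. They remark that the theory of isometric immersions, which is extensive in the H\"older and smooth classes, seems to have no counterpart for Sobolev maps.

The H\"older theory in large codimension has two branches. Nash showed that a continuous metric has a $C^1$ isometric embedding \cite{N1}. K\"all\'en \cite{Ka} showed that a $C^r$ metric with $r<2$ has one of class $C^{1,\alpha}$ for every $\alpha<r/2$; see \cite{Le,LL} for recent results in lower codimension. These constructions cancel an error in the metric by the \emph{quadratic} effect of an oscillation. The second branch uses the \emph{linear} effect of a perturbation of a free map. It gives $C^r$ embeddings of $C^r$ metrics for $r>2$, by work of Nash \cite{N2}, Jacobowitz \cite{Ja} and G\"unther \cite{Gu}. Bending energies involve exactly two derivatives, and so lie between the branches. For a $C^2$ metric, these theorems do not provide an embedding with second derivatives in any $L^p$.

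For Sobolev immersions, much is known about necessary conditions. The Gauss equation shows that the metric induced by a $W^{2,p}$ immersion has curvature in $L^{p/2}$. Toro \cite{To} and M\"uller and \v{S}ver\'ak \cite{MS} found that $W^{2,2}$ surfaces are better behaved than this suggests. The explanation in \cite{MS} is that the curvature lies in the Hardy space, so that the conformal factor is continuous. Conversely, a Sobolev immersion can be recovered from a given weak solution of the Gauss--Codazzi--Ricci equations \cite{CL}, and solutions have been constructed for special classes of surfaces; see \cite{Li} and its references.

In this paper we prove that, for $p\ge m$ and in large codimension, the necessary conditions are sufficient. No regularity is lost in either direction. For surfaces this determines exactly which continuous metrics have an immersion of finite bending energy in some Euclidean space. For example, a surface of nonnegative curvature and bounded conformal factor has one if and only if its curvature is in $L\log L$. To our knowledge, sufficiency is new for every $m\ge2$ and every $p$.

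The proof uses both branches of the H\"older theory. A free map with second derivatives of size $\sigma$ can correct, by its linear effect, curvature that is small compared with $\sigma^2$. We show that it can do so outside a small open set without losing its freeness. On that set we build a new free map with larger $\sigma$, using the quadratic effect, and we repeat. The twist is Nash's \cite{N1}, and the splitting of the quadratic term is G\"unther's \cite{Gu}. The truncation of Sobolev functions goes back to Calder\'on, Zygmund and Liu \cite{Liu}, and its repeated use to solve an equation off a small set recalls Alberti's theorem on gradients \cite{Al}. Oscillations whose wavelength shrinks near the set where the map is already isometric appear in the work of Cao and Sz\'ekelyhidi \cite{CS}. The critical case $p=m$ needs one further step, which concentrates the available slack in the metric on a sparse set.

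The question in \cite{KS} also concerns small codimension, in particular surfaces in $\R^3$. There, local obstructions exist even for smooth immersions of smooth metrics \cite{OA}. We do not address that case.

\section{Problem statement and main result}

Let $S$ be a closed connected smooth manifold of dimension $m\ge2$, and let $g$ be a continuous Riemannian metric on $S$. A Lipschitz map $u:S\to\R^n$ is an \emph{isometric immersion} if $u^*\euc=g$ a.e., where $\euc$ is the Euclidean metric. We write $du\cdot dw$ for the symmetric tensor with components $\frac12(\partial_iu\cdot\partial_jw+\partial_ju\cdot\partial_iw)$, and $dw^2=dw\cdot dw$.

For a symmetric tensor $e$ in a chart, set
\[
(\inc e)_{ijkl}=\partial_{jk}e_{il}+\partial_{il}e_{jk}-\partial_{ik}e_{jl}-\partial_{jl}e_{ik}.
\]
If $g\in W^{1,p}$ with $p\ge2$, then its Riemann tensor is the distribution $\frac12\inc g+Q$, where $Q$ is quadratic in the first derivatives of $g$ and so belongs to $L^{p/2}$. Let $\hh^1$ be the local Hardy space of Goldberg \cite{Go}, and let $\hh^b=L^b$ for $b>1$. A distribution is in $\hh^b_{\rm loc}$ if its product with every test function is in $\hh^b$. Put
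\[
N=(4m+2)(m^2+2m).
\]

\begin{theorem}\label{th:main}
Let $m\le p<\infty$. The following are equivalent.
\begin{enumerate}
\item[(a)] $(S,g)$ has a $W^{2,p}$ isometric immersion in some Euclidean space.
\item[(b)] $g\in W^{1,p}$, and $\inc g\in\hh^{p/2}_{\rm loc}$ in every chart.
\item[(c)] $(S,g)$ has a bi-Lipschitz $W^{2,p}$ isometric embedding in $\R^{N+2m}$.
\end{enumerate}
For $p>2$, condition (b) says that $g\in W^{1,p}$ and that the Riemann tensor of $g$ is in $L^{p/2}$.
\end{theorem}

Clearly (c) implies (a). For $u\in W^{2,2}$, third derivatives cancel in the identity
\begin{equation}\label{eq:gauss}
\big(\inc(du^2)\big)_{ijkl}=2\,(\partial_{ik}u\cdot\partial_{jl}u-\partial_{il}u\cdot\partial_{jk}u).
\end{equation}
The right-hand side is a sum of $2\times2$ Jacobians of $W^{1,p}$ functions. It is in $L^{p/2}$, and for $p=2$ it is in $\hh^1_{\rm loc}$ by the theorem of Coifman, Lions, Meyer and Semmes \cite{CLMS}. Thus (a) implies (b). Sections~\ref{sec:prelim}--\ref{sec:conv} prove that (b) implies (c).

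Fix a smooth embedding $S\subset\R^{2m}$, and let $\gamma$ be the induced metric. Norms, distances, volumes and the connection $\nabla$ refer to $\gamma$. For a $1$-form $\omega$, set $(\calD\omega)_{ij}=\nabla_i\omega_j+\nabla_j\omega_i$. Then
\begin{equation}\label{eq:lin}
2\,du\cdot dw=\calD(w\cdot du)-2\,w\cdot\nabla^2u.
\end{equation}

The construction has three parameters, chosen in this order: a small $\eps$, a much smaller $\theta$, and a large $\lambda_0$. We set
\[
q=13p,\qquad \lambda_k=\theta^{-6k}\lambda_0,\qquad \sigma_k=\theta^{-14}\lambda_k .
\]
Constants denoted by $C$ or implied by $\lesssim$ may depend on $S$, $g$ and $p$, but not on $\eps$, $\theta$, $\lambda_0$ or $k$. Constants $C_\eps$ may also depend on $\eps$. They are absorbed by any positive power of $\theta$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hardy spaces and majorants}

We use the following facts for $1\le b<\infty$; see \cite{Go}. Multiplication by test functions and the operators $\partial^\alpha(1-\Delta)^{-1}$, $|\alpha|\le2$, are bounded on $\hh^b$. We have $\hh^b\subset L^b$, and compactly supported functions in $L^c$ lie in $\hh^b$ if $c>1$ and $c\ge b$. Finally, for a test function $\psi$ and $\psi_t=t^{-m}\psi(\cdot/t)$, the maximal operator
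\begin{equation}\label{eq:max}
f\mapsto\sup\{|f*\psi_t(y)|:\ |y-x|\le t\le1\}
\end{equation}
is bounded from $\hh^b$ to $L^b$.

\begin{definition}
Let $\varphi$ be a $W^{1,1}$ tensor field, with fixed representatives of $\varphi$ and $\nabla\varphi$. A function $H$ with values in $[0,\infty]$ is a \emph{majorant} of $\varphi$ if, for every $L>0$, some field of $C^{1,1}$ norm at most $L$ agrees with $\varphi$ to first order at every point of $\{H\le L\}$.
\end{definition}

Having a majorant in $L^b$ is preserved by sums and by multiplication with smooth compactly supported fields. The next lemma is a form of the pointwise description of Hardy--Sobolev spaces; compare \cite{Mi}.

\begin{lemma}\label{lm:maj}
Let $\varphi$ be a function on $\R^m$ whose derivatives of order at most two are in $\hh^b$. There is a function $H\ge|\varphi|+|D\varphi|$, with $L^b$ norm controlled by the norms of these derivatives, such that
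\begin{equation}\label{eq:point}
\frac{|\varphi(y)-\varphi(x)-D\varphi(x)(y-x)|}{|x-y|^2}+\frac{|D\varphi(y)-D\varphi(x)|}{|x-y|}\le H(x)+H(y)
\end{equation}
for all $x\ne y$. Any such $H$ is, up to a constant factor, a majorant of $\varphi$.
\end{lemma}

\begin{proof}
Let $\phi$ be a radial mollifier, and write $y\phi(y)=D\psi(y)$ with $\psi$ a test function. Then
\[
\partial_t(\varphi*\phi_t)=-t\,\Delta\varphi*\psi_t,\qquad
\partial_tD(\varphi*\phi_t)=-\Delta\varphi*(D\psi)_t .
\]
Let $H_0$ be the sum of $|\varphi|+|D\varphi|$ and the maximal functions \eqref{eq:max} of $D^2\varphi$ for the kernels $\phi,\psi,D\psi$. Set $H_0=\infty$ off the Lebesgue points of $\varphi$ and $D\varphi$. For $t\le1$ we get
\[
|\varphi-\varphi*\phi_t|\lesssim t^2H_0,\qquad |D\varphi-D\varphi*\phi_t|\lesssim tH_0,
\]
and $|D^2\varphi*\phi_t|\lesssim H_0(x)$ on $B(x,t)$. Taking $t=|x-y|$ proves \eqref{eq:point} with $H=CH_0$. The case $|x-y|>1$ is immediate. The last assertion is Whitney's extension theorem in $C^{1,1}$ \cite[Ch.~VI]{St}.
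\end{proof}

\subsection{Splitting a symmetric tensor}

\begin{lemma}\label{lm:split}
Let $B$ be a coordinate ball, let $1<c<\infty$, and let $1\le b\le c$. Every symmetric tensor $e$ supported in $B$ can be written as $e=\calD\omega+f$, where $\omega$ and $f$ depend linearly on $e$, are supported in $2B$, and satisfy
\[
\|\omega\|_{W^{2,c}}\lesssim\|e\|_{W^{1,c}},\qquad
\sum_{l\le2}\|D^lf\|_{\hh^b}\lesssim\|e\|_{W^{1,c}}+\|\inc e\|_{\hh^b}.
\]
\end{lemma}

\begin{proof}
Let $\zeta_j=\partial_ke_{kj}-\frac12\partial_je_{kk}$, with summation over $k$. The definition of $\inc$ gives
\[
(1-\Delta)e_{ij}=e_{ij}+(\inc e)_{kikj}-\partial_i\zeta_j-\partial_j\zeta_i .
\]
Apply $(1-\Delta)^{-1}$, and multiply by a cutoff $\chi$ supported in $2B$ and equal to $1$ on $B$. Take $\omega=-\chi(1-\Delta)^{-1}\zeta$. Then $f=e-\calD\omega$ is the sum of $\chi(1-\Delta)^{-1}(e_{ij}+(\inc e)_{kikj})$ and of smooth compactly supported multiples of $(1-\Delta)^{-1}\zeta$. The estimates follow.
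\end{proof}

\subsection{Variable scales}

A \emph{scale} is a $\frac1{100}$-Lipschitz function $d:S\to[0,d_*]$, where $d_*>0$ is small in terms of $\gamma$. Its \emph{domain} is the open set $U=\{d>0\}$. We can cover $U$ by balls $B_i=B(x_i,d(x_i))$ such that the balls $20B_i\subset U$ have bounded overlap.

We write $w=O(a;d)$ if $|\nabla^lw|\le C_l\,a\,d^{-l}$ on $U$ for all $l\ge0$. There is a partition of unity $\chi_i=O(1;d)$ with $\chi_i$ supported in $2B_i$. The smooth function $\tilde d=\sum\chi_id(x_i)$ is comparable to $d$ and is $O(d;d)$. Set
\[
[w]_d=|\nabla^2w|+\frac{|\nabla w|}{d}+\frac{|w|}{d^2},\qquad
\|w\|_d=\sup_{x\in U}\Big(\frac1{|B(x,d(x))|}\int_{B(x,d(x))}[w]_d^q\Big)^{1/q}.
\]
Since $q>m$, Morrey's inequality gives
\begin{equation}\label{eq:morrey}
|w|/d^2+|\nabla w|/d\lesssim\|w\|_d .
\end{equation}
If $[w]_d$ is bounded, then the extension of $w$ by zero is in $C^{1,1}(S)$.

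We define a smoothing operator by $\calS_dw=\sum\chi_iP_i$. Here $P_i$ is the $L^2(3B_i)$ projection of $w$, in normal coordinates at $x_i$, on polynomials of degree at most two. Let $N_j(x)$ be the $L^q$ mean of $\sum_{l\le j}|\nabla^lw|$ over $B(x,10d(x))$. For $\R^N$-valued functions and $j\ge1$, the term $l=0$ may be omitted. Poincar\'e's inequality gives
\begin{equation}\label{eq:smooth}
\begin{gathered}
\nabla^j\calS_dw=O(N_j;d)\qquad(j=0,1,2),\\
\text{the $L^q$ mean of $[w-\calS_dw]_d$ on $B(x,d(x))$ is }\lesssim d^{\,j-2}N_j(x)\qquad(j=2,3).
\end{gathered}
\end{equation}
The same holds with suprema in place of $L^q$ means.

\begin{lemma}\label{lm:trunc}
Let $v:U\to\R^N$ with $\|v\|_d<\infty$, and let $L>0$. There is a function $\tau$ such that
\[
[\tau]_d\le L,\qquad \|\tau\|_d\lesssim\|v\|_d,\qquad |\{\tau\ne v\}|\lesssim(\|v\|_d/L)^q\,|U| .
\]
\end{lemma}

\begin{proof}
Rescale $B_i$ to unit size and apply Lemma~\ref{lm:maj} with $b=q$ to $\chi_iv$. This gives $\tau_i$ with $[\tau_i]_d\le cL$ on $3B_i$, equal to $\chi_iv$ off a set of measure $\lesssim(\|v\|_d/L)^q|B_i|$. Multiply $\tau_i$ by a cutoff supported in $3B_i$ and equal to $1$ on $2B_i$, and sum over $i$. For a small constant $c$, the sum $\tau$ has $[\tau]_d\le L$. The exceptional set has the stated density in each ball $B(x,d(x))$, and the derivatives of $\tau$ and $v$ agree a.e.\ outside it. This proves the other two bounds.
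\end{proof}

\begin{lemma}\label{lm:gunther}
There are forms $\omega(w,w')$ and $f(w,w')$, symmetric and bilinear in $w,w':U\to\R^N$, such that $dw\cdot dw'=\calD\omega+f$ and, whenever $\sigma d\le1$,
\[
\sigma\|\omega\|_d+\|f\|_d\lesssim\big(\sup[w]_d\big)\,\|w'\|_d .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm:split} with $b=c=q$ to $\chi_i\,dw\cdot dw'$, in normal coordinates rescaled by $d(x_i)$, and sum over $i$. By the polarized form of \eqref{eq:gauss}, $\inc(\chi_i\,dw\cdot dw')$ involves at most two derivatives of each of $w$ and $w'$. On scaling back, the bound for $\omega$ gains a factor $d(x_i)\le1/\sigma$.
\end{proof}

\subsection{Free maps}

Let $\sigma d\le1$. A map $u:U\to\R^N$ is \emph{$(\sigma,d)$-free with constant $K$} if two conditions hold. First, $|\nabla^lu|\le K\sigma d^{2-l}$ for $2\le l\le4$. Second, at every point the linear map
\[
\R^N\to T^*S\oplus S^2T^*S,\qquad w\mapsto(w\cdot du,\ \sigma^{-1}w\cdot\nabla^2u),
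\]
is onto, with singular values in $[1/K,K]$. Let $\calP(\omega,f)$ be the shortest vector $w$ with $w\cdot du=\omega$ and $-2w\cdot\nabla^2u=f$. By \eqref{eq:lin},
\begin{equation}\label{eq:P}
2\,du\cdot d\calP(\omega,f)=\calD\omega+f,\qquad
\|\calP(\omega,f)\|_d\le C(K)\big(\|\omega\|_d+\sigma^{-1}\|f\|_d\big).
\end{equation}
If also $\nabla^2u=O(\sigma;d)$, then $\calP$ is a linear function of $(\omega,f/\sigma)$ with coefficients $O(1;d)$.

\subsection{The twist}

\begin{lemma}\label{lm:twist}
There is a constant $C_*$, depending only on $S$ and $g$, with the following property. Let $\ell$ be a scale with domain $U$, and let $\sigma>0$. Suppose that a map $u$, a positive function $\rho$ and a symmetric tensor $E$ on $U$ satisfy
\begin{gather*}
\tfrac12g\le u^*\euc\le2g,\qquad \tfrac14\rho^2\gamma\le E\le4\rho^2\gamma,\qquad \rho\le\theta,\qquad s:=\rho/\sigma\le\theta\ell,\\
\nabla^2u=O(\rho/\ell;\ell),\qquad \rho=O(\rho;\ell),\qquad E=O(\rho^2;\ell).
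\end{gather*}
Let $\theta$ be small in terms of finitely many of the constants in these bounds. Then $s$ is a scale, and there is $z=O(\rho s;s)$ such that $u+z$ is $(\sigma,s)$-free with constant $C_*$ and
\[
(u+z)^*\euc=u^*\euc+E+O(\theta\rho^2;s).
\]
Each bound in the conclusion uses only finitely many derivatives in the hypotheses.
\end{lemma}

\begin{proof}
The function $s$ is a scale because $|\nabla s|\lesssim\theta$.

We first construct a partition of unity. Choose functions $\eta_j$ of $\tilde\ell$ with $\sum\eta_j^2=1$, where $\eta_j$ is supported in $\{2^{j-1}<\tilde\ell<2^{j+1}\}$. For each $j$ take $2m+1$ cubical grids in $\R^{2m}$ of side $c2^j$, translated by multiples of $c2^j(1,\dots,1)/(2m+1)$. Each coordinate of a point is at distance less than $c2^j/(4m+2)$ from the walls of at most one grid. Hence every point lies at least that deep in a cube of some grid. We can therefore choose cutoffs for the cubes whose squares sum to one. Multiplying them by $\eta_j$ gives functions $\psi_i=O(1;\ell)$ on $U$ with $\sum\psi_i^2=1$ and with supports of diameter $\lesssim c\ell$.

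Color $\psi_i$ by its grid and by the parity of $j$. There are $4m+2$ colors, and functions of one color have disjoint supports. Split $\R^N$ into orthogonal blocks of dimension $m^2+2m$, one for each color.

Fix covectors $\xi_\alpha$ on $\R^m$, $1\le\alpha\le m(m+1)/2$, whose squares form a basis of the symmetric tensors. Pick $x_i$ in the support of $\psi_i$. After a linear change of normal coordinates at $x_i$, we have $E(x_i)=\rho(x_i)^2\sum\xi_\alpha\otimes\xi_\alpha$. If $c$ is small, then on this support
\[
E=\sum_\alpha a_{i\alpha}^2\,\xi_\alpha\otimes\xi_\alpha,\qquad \rho/2\le a_{i\alpha}\le2\rho,\qquad a_{i\alpha}=O(\rho;\ell).
\]
In the block of $\psi_i$ choose orthonormal vectors $e_{i\alpha},e'_{i\alpha}$ that are orthogonal to the image of $du(x_i)$. With $s_i=s(x_i)$, set
\[
n_{i\alpha}=\cos(\xi_\alpha\cdot x/s_i)\,e_{i\alpha}+\sin(\xi_\alpha\cdot x/s_i)\,e'_{i\alpha},\qquad
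z_0=\sum_{i,\alpha}s_i\psi_ia_{i\alpha}\,n_{i\alpha}.
\]
At each point the planes that occur are mutually orthogonal, so
\[
dz_0^2=E+\sum s_i^2\,d(\psi_ia_{i\alpha})^2=E+O(\theta^2\rho^2;s).
\]
Since $e_{i\alpha}\cdot du$ and $e'_{i\alpha}\cdot du$ are $O(\rho;\ell)$ on the support of $\psi_i$, the normal component $z$ of $z_0$ satisfies $z=z_0+O(\rho^2s;s)$. By \eqref{eq:lin},
\[
(u+z)^*\euc-u^*\euc=-2z\cdot\nabla^2u+dz^2=E+O\big(\rho^2(s/\ell+\rho);s\big),
\]
which is the required formula. Moreover,
\[
\sigma^{-1}\nabla^2(u+z)=-\sum_{i,\alpha}\frac{\psi_ia_{i\alpha}}{\sigma s_i}\,n_{i\alpha}\,\xi_\alpha\otimes\xi_\alpha+O(\theta;s).
\]
The $n_{i\alpha}$ are orthonormal and are normal to $u+z$ up to $O(\theta)$. At every point some $\psi_i^2$ is at least $1/(4m+2)$. Testing with tangent vectors and with the $n_{i\alpha}$ for this $i$ gives the bounds on the singular values. A derivative that falls on anything other than a trigonometric factor gains a factor $\theta$. So for small $\theta$ the freeness constant depends only on $S$ and $g$.
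\end{proof}

\section{Truncated metrics}\label{sec:trunc}

\begin{lemma}\label{lm:dec}
Condition (b) of Theorem~\ref{th:main} implies that
\begin{equation}\label{eq:dec}
g=A+\calD X,
\end{equation}
where $A\in W^{1,p}$ has a majorant $H_A\in L^{p/2}$ and $X$ has a majorant $H_X\in L^p$.
\end{lemma}

\begin{proof}
Let $\chi$ belong to a finite partition of unity subordinate to coordinate balls. Then $\inc(\chi g)-\chi\inc g\in L^p$, so $\inc(\chi g)\in\hh^{p/2}$. Apply Lemma~\ref{lm:split} to $\chi g$ with $c=p$ and $b=p/2$, then apply Lemma~\ref{lm:maj}, and sum. Since $X\in W^{2,p}$, we have $A=g-\calD X\in W^{1,p}$.
\end{proof}

From now on we use only \eqref{eq:dec} and the continuity of $g$. By the Vitali--Carath\'eodory theorem there is a lower semicontinuous $\Lambda\in L^p$ with
\[
\Lambda\ge H_A^{1/2}+H_X+|\nabla A|,
\]
and with $\Lambda=\infty$ on the null set where \eqref{eq:dec} fails. Let $M$ be the uncentered maximal operator on $S$, let $\beta=m-\frac1{12}$, and set
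\[
O_k=\{M(\Lambda^\beta)>\lambda_k^\beta\},\qquad t_k=\dist(\cdot,S\setminus O_k).
\]
The sets $O_k$ are open and decreasing, and $\Lambda\le\lambda_k$ off $O_k$. Choose $A_k$ and $X_k$ that agree with $A$ and $X$ to first order off $O_k$, with
\[
\|A_k\|_{C^{1,1}}\le\lambda_k^2,\qquad\|X_k\|_{C^{1,1}}\le\lambda_k .
\]
Put $g_k=A_k+\calD X_k$. Then $g_k=g$ off $O_k$.

\begin{proposition}\label{pr:Ok}
We have $\sum_k\lambda_k^p|O_k|<\infty$. If $\lambda_0$ is large, then for all $k$,
\begin{equation}\label{eq:small}
\sigma_kt_k\le\theta^5,\qquad|g_k-g|\le\theta^7 .
\end{equation}
If $t_k(x)\le100r$ and $r\le3d_*$, then
\begin{equation}\label{eq:sparse}
|O_{k+1}\cap B(x,r)|\lesssim\theta^{6m-1/2}\,r^m .
\end{equation}
\end{proposition}

\begin{proof}
Since $\beta<p$, the function $M(\Lambda^\beta)^{1/\beta}$ is in $L^p$. So the sum is finite, and its terms tend to zero uniformly as $\lambda_0\to\infty$. Because $p\ge m$,
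\[
(\lambda_kt_k)^m\lesssim\lambda_k^m|O_k|\le\lambda_k^p|O_k| ,
\]
which gives the first bound in \eqref{eq:small}. At a point off $O_k$ we have $g_k=g$ and $|\nabla A_k|\le\lambda_k$. Within distance $t$ of such a point, $g_k$ varies by at most $C(\lambda_kt+\lambda_k^2t^2)$. The second bound now follows from the uniform continuity of $g$.

If $t_k(x)\le100r$, then the mean of $\Lambda^\beta$ is $\lesssim\lambda_k^\beta$ on every ball of radius at least $r$ that meets $B(x,r)$. For small $\theta$, a point of $B(x,r)$ can thus belong to $O_{k+1}$ only through a ball of radius less than $r$. The weak $(1,1)$ inequality on $B(x,3r)$ bounds the measure of these points by $C(\lambda_k/\lambda_{k+1})^\beta r^m$. This is \eqref{eq:sparse}.
\end{proof}

The iteration alternates between two kinds of approximate solutions.

\begin{definition}
A \emph{configuration of order $k$} consists of a map $u\in C^{1,1}(S;\R^N)$, a scale $d$ with domain $U$, and fields $\omega,f$ on $U$, such that $\sigma_kd\le\theta^3$ and
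\[
g_k-u^*\euc=0\ \text{ off }U,\qquad g_k-u^*\euc=\calD\omega+f\ \text{ on }U .
\]
It is \emph{fresh} if $u$ is $(\sigma_k,d)$-free with constant $C_*$ and
\[
t_k\le\eps d,\qquad\|\omega\|_d\le\theta^{1/2}\sigma_k,\qquad\|f\|_d\le\theta^{1/2}\sigma_k^2 .
\]
It is \emph{spent} if $u$ is $(\sigma_k,d)$-free with constant $C$, if $\nabla^2u=O(\sigma_k;d)$, and if
\[
t_k\le100d,\qquad\|\omega\|_d\le C\eps\sigma_k,\qquad\|f\|_d\le C\eps\sigma_k^2 .
\]
\end{definition}

In both cases $U\supset O_k$. The constants for a spent configuration are those produced by Proposition~\ref{pr:corr}. They depend only on $C_*$, $S$ and $p$. The definition of a fresh configuration involves no constant other than $C_*$. So constants do not accumulate in the iteration.

\section{Correction}

A fresh configuration can be made isometric on most of its domain.

\begin{proposition}\label{pr:corr}
Given a fresh configuration of order $k$, with map $u$ and domain $U$, there is a spent configuration of order $k$, with map $u'$ and domain $U'\subset U$, such that
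\[
|U'|\le|O_k|+\tfrac12\theta^{6p}|U| .
\]
The difference $u'-u$ vanishes to first order off $U$ and has $C^{1,1}$ norm $\lesssim\sigma_k$.
\end{proposition}

Write $\sigma=\sigma_k$, and let $s$ be the scale of the fresh configuration. We first solve the equation off a small set.

\begin{lemma}\label{lm:lusin}
There are $w,v:U\to\R^N$ such that
\begin{gather*}
g_k-(u+w)^*\euc=2\,du\cdot dv,\\
[w]_s\le2\eps\sigma,\qquad\|v\|_s\lesssim\theta^{1/2}\sigma,\qquad|\{v\ne0\}|\lesssim(\theta^{1/2}/\eps)^q|U| .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\calB(w,w')$ be the result of applying $\calP$ to the pair given by Lemma~\ref{lm:gunther}. By \eqref{eq:P},
\[
2\,du\cdot d\calB(w,w')=dw\cdot dw',\qquad
\|\calB(w,w')\|_s\lesssim\sigma^{-1}\big(\sup[w]_s\big)\|w'\|_s .
\]
Start from $w_0=0$ and $v_0=\calP(\omega,f)$, so that $\|v_0\|_s\lesssim\theta^{1/2}\sigma$. Given $w_j$ and $v_j$, let $\tau_j$ be the truncation of $v_j$ from Lemma~\ref{lm:trunc} with $L=2^{-j}\eps\sigma$. Set
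\[
w_{j+1}=w_j+\tau_j,\qquad v_{j+1}=\calB(w_j,w_j)-\calB(w_{j+1},w_{j+1})=-\calB(w_j+w_{j+1},\tau_j).
\]
Then $[w_j]_s\le2\eps\sigma$ for all $j$. Hence $\|v_{j+1}\|_s\le C\eps\|v_j\|_s\le\frac14\|v_j\|_s$ for small $\eps$. Let $w=\sum\tau_j$ and
\[
v=\sum_j(v_j-\tau_j)=v_0-\calB(w,w)-w .
\]
Applying $2\,du\cdot d$ to this identity gives the required equation. Also $\|v\|_s\lesssim\|v_0\|_s$. Finally, $v$ vanishes outside the union of the sets $\{\tau_j\ne v_j\}$, and the $j$th of these has measure $\lesssim(2^{-j}\theta^{1/2}/\eps)^q|U|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:corr}]
By Morrey's inequality, $v$ is $C^1$ on $U$. Define the open set
\[
U'=O_k\cup\{x\in U:\ |v|+|\nabla v|>0\}\cup\{x\in U:\ M(1_U[v]_s^q)>(\eps\sigma)^q\}.
\]
The last two sets have measure at most $C_\eps\theta^{q/2}|U|$. Since $q/2>6p$, the bound on $|U'|$ follows. Off $U'$ we have $(u+w)^*\euc=g_k$. The new scale is
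\[
d=\min\big\{\tfrac1{100}\dist(\cdot,S\setminus U'),\ \eps s\big\}.
\]
Its domain is $U'$, and it satisfies $t_k\le100d$ and $\sigma d\le\theta^3$.

We claim that $\|v\|_d\lesssim\eps\sigma$. If $d(x)=\eps s(x)$, the $L^q$ mean of $[v]_d$ on $B(x,d(x))$ is at most $C_\eps\|v\|_s\le\eps\sigma$. Otherwise there is a point $x_0\in U\setminus U'$ at distance $100d(x)$ from $x$. At $x_0$, both $v$ and $\nabla v$ vanish, and the $L^q$ mean of $|\nabla^2v|$ on $B(x_0,101d(x))$ is at most $\eps\sigma$. The claim then follows from Morrey's inequality on that ball.

Let $u'=\calS_d(u+w)$ on $U'$ and $u'=u+w$ elsewhere, and put $r=u+w-u'$. Apply \eqref{eq:smooth}, with suprema, to $u$ with $j=3$ and to $w$ with $j=2$. This gives
\[
[r]_d\lesssim\sigma d/s+\eps\sigma\lesssim\eps\sigma .
\]
Also $\nabla^2u'=O(\sigma;d)$, with constants that depend only on the bound for two derivatives of $u+w$. Since $|du'-du|+\sigma^{-1}|\nabla^2u'-\nabla^2u|\lesssim\eps$, the map $u'$ is $(\sigma,d)$-free. On $U'$,
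\[
g_k-u'^*\euc=2\,du\cdot dv+2\,du'\cdot dr+dr^2 .
\]
Split the first two terms by \eqref{eq:lin}, and the third by Lemma~\ref{lm:gunther} at the scale $d$. The result has the form $\calD\omega'+f'$ with $\|\omega'\|_d\lesssim\eps\sigma$ and $\|f'\|_d\lesssim\eps\sigma^2$. The assertion about $u'-u=w-r$ follows from the bounds on $[w]_s$ and $[r]_d$.
\end{proof}

\section{Renewal}

We now replace a spent configuration by a fresh one with larger second derivatives.

\begin{proposition}\label{pr:renew}
Given a spent configuration of order $k$, with map $u$ and domain $U$, there is a fresh configuration of order $k+1$, with map $u'$ and the same domain. The difference $u'-u$ vanishes to first order off $U$ and has $C^{1,1}$ norm $\lesssim\sigma_{k+1}$.
\end{proposition}

Write $\sigma=\sigma_k$ and $\sigma'=\sigma_{k+1}=\theta^{-6}\sigma$. Let $d$ be the given scale, and let $\ell=\theta^4d$.

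To twist $u$ we must first make it short. Its freeness lets us shorten the metric by $\eps\sigma^2d^2\gamma$. This is too little on the set
\[
Z=\{x\in U:\ t_{k+1}(x)>\eps^2\theta^6d(x)\},
\]
where the next truncation of $g$ is coarse. But $Z$ is sparse, so a tangential displacement can compress a neighborhood of $Z$ strongly while stretching the rest of $U$ very little.

\begin{lemma}\label{lm:boost}
We have $t_{k+1}\lesssim\theta^{23/4}d$. There are a smooth $1$-form $Y$ and a smooth function $\mu\ge0$ on $U$ such that:
\begin{enumerate}
\item $\mu\le C_\eps\theta^{-3/2}\sigma^2d^2$ on $U$, and $\mu\gtrsim\theta^{-1}\sigma^2d^2$ on $Z$.
\item $\mu(x)=0$ unless $Z$ meets $B(x,2d(x))$.
\item $\frac12\mu\gamma\le\calD Y\le3\mu\gamma$, up to an error of size $C_\eps\theta^{1/2}\sigma^2d^2$.
\item $\mu$ and $\calD Y$ are $O(\mu+\eps\sigma^2d^2;\ell)$.
\item $|Y|\lesssim\eps\sigma d^2$ and $\nabla Y=O(\eps\sigma d;\ell)$.
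\end{enumerate}
\end{lemma}

\begin{proof}
The ball of radius $\min\{t_{k+1}(x),d(x)\}$ about $x$ lies in $O_{k+1}$. So \eqref{eq:sparse} gives $t_{k+1}\lesssim\theta^{6-1/(2m)}d$, which implies the first assertion.

Choose a maximal family of points $x_j\in Z$ for which the balls $B(x_j,\eps^2\theta^6d_j)$ are disjoint, where $d_j=d(x_j)$. These balls lie in $O_{k+1}$. By \eqref{eq:sparse}, each ball $B(x,2d(x))$ contains at most $C_\eps\theta^{-1/2}$ of the points $x_j$. By maximality, each point of $Z$ is within $\theta^4d_j$ of some $x_j$.

Let $r_j$ be the distance from $x_j$. Let $\kappa$ be a cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
\begin{gather*}
\varphi_j=\big(1+r_j^2/(\theta^4d_j)^2\big)^{-1/4},\qquad
\mu_j=\theta^{-1}\sigma^2d_j^2\,\kappa(r_j/d_j)\,\varphi_j,\\
\mu=\sum_j\mu_j,\qquad Y=\sum_j\mu_j\,\nabla(r_j^2/2).
\end{gather*}
Items 1 and 2 are immediate. We have $\nabla^2(r_j^2/2)=\gamma+O(r_j^2)$ and $-\frac12\varphi_j\le r_j\,\partial\varphi_j/\partial r_j\le0$. Hence the eigenvalues of $\calD(\varphi_j\nabla(r_j^2/2))$ lie between $\varphi_j/2$ and $3\varphi_j$.

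Where the cutoff is not constant, $\varphi_j\lesssim\theta^2$. So the terms in $\mu$ and $\calD Y$ that come from this region total at most $C_\eps\theta^{-1/2}\theta^{-1}\theta^2\sigma^2d^2$, with a further factor $d^{-1}$ for each derivative. Where the cutoff equals $1$, each derivative costs at most $C/\ell$. This proves items 3 and 4.

Finally, $|Y|/d$ and $\ell^l|\nabla^{l+1}Y|$ are at most $C_lC_\eps\theta^{-3/2}\sigma^2d^2$. Since $\sigma d\le\theta^3$, this proves item 5.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:renew}]
\emph{Shortening.} Let $\omega^\flat=\calS_\ell\omega$ and $f^\flat=\calS_\ell f$. Using the operator $\calP$ of the spent map $u$, define
\[
y=\calP\big(\omega^\flat-Y,\ f^\flat-\eps\sigma^2\tilde d^{\,2}\gamma\big).
\]
By \eqref{eq:morrey}, by \eqref{eq:smooth} with $j=0,1$, and by item 5 of Lemma~\ref{lm:boost},
\[
|y|\lesssim\eps\sigma d^2,\qquad dy=O(\eps\sigma d;\ell).
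\]
By \eqref{eq:P},
\begin{equation}\label{eq:short}
g_k-(u+y)^*\euc=\calD(\omega-\omega^\flat)+(f-f^\flat)+E,\qquad
E=\eps\sigma^2\tilde d^{\,2}\gamma+\calD Y-dy^2 .
\end{equation}
Put $\rho^2=\eps\sigma^2\tilde d^{\,2}+\mu$ and $s=\rho/\sigma'$. We have $dy^2=O(\eps^2\sigma^2d^2;\ell)$. So for small $\eps$ and $\theta$, Lemma~\ref{lm:boost} gives
\[
\tfrac14\rho^2\gamma\le E\le4\rho^2\gamma,\qquad E=O(\rho^2;\ell),\qquad\rho=O(\rho;\ell),
\]
and
\begin{equation}\label{eq:s}
\eps^{1/2}\theta^6d\lesssim s\le\theta^5d=\theta\ell\ \text{ on }U,\qquad s\gtrsim\theta^{11/2}d\ \text{ on }Z .
\end{equation}

\emph{The new scale.} We check that $t_{k+1}\le\eps s$. Off $Z$ this follows from \eqref{eq:s} and the definition of $Z$. On $Z$ it follows from \eqref{eq:s} and $t_{k+1}\lesssim\theta^{23/4}d$.

We also check that $\sigma's=\rho\le\theta^3$. Where $\mu=0$ we have $\rho\le\sigma d\le\theta^3$. Where $\mu\ne0$ there is a point of $Z$ nearby, so \eqref{eq:small} gives
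\[
\sigma d\lesssim\eps^{-2}\sigma'\sup t_{k+1}\le\eps^{-2}\theta^5 .
\]
Since $\rho\le\theta^{-1}\sigma d$, the bound holds there too.

\emph{Twisting.} We have $\nabla^2(u+y)=O(\sigma+\eps\sigma d/\ell;\ell)=O(\rho/\ell;\ell)$. By \eqref{eq:morrey} and \eqref{eq:small}, the metric $(u+y)^*\euc$ is within $C\theta^3$ of $g$. So Lemma~\ref{lm:twist} applies to $u+y$, with $\sigma'$ in place of $\sigma$. It gives a map $u'=u+y+z$ that is $(\sigma',s)$-free with constant $C_*$. By \eqref{eq:short}, $g_{k+1}-u'^*\euc=\calD\omega'+f'$, where
\[
\omega'=(\omega-\omega^\flat)+(X_{k+1}-X_k),\qquad
f'=(f-f^\flat)+(A_{k+1}-A_k)+O(\theta\rho^2;s).
\]

\emph{The new error.} Passing from a mean on a $d$-ball to a mean on an $s$-ball costs a factor $(d/s)^{m/q}$. Passing from $[\,\cdot\,]_\ell$ to $[\,\cdot\,]_s$ costs a factor $(\ell/s)^2$. Since $6m/q<\frac12$, we obtain from \eqref{eq:smooth} and \eqref{eq:s} that
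\[
\|\omega-\omega^\flat\|_s\le C_\eps\theta^{-9/2}\sigma=C_\eps\theta^{3/2}\sigma',\qquad
\|f-f^\flat\|_s\le C_\eps\theta^{-9/2}\sigma^2\le\theta\sigma'^2 .
\]
The fields $X_{k+1}-X_k$ and $A_{k+1}-A_k$ vanish to first order off $O_k$, and $t_k/s\le C_\eps\theta^{-6}$. Therefore
\[
[X_{k+1}-X_k]_s\le C_\eps\theta^{-12}\lambda_{k+1}=C_\eps\theta^2\sigma',\qquad
[A_{k+1}-A_k]_s\le C_\eps\theta^{-12}\lambda_{k+1}^2\le\theta\sigma'^2 .
\]
The last term in $f'$ contributes at most $C\theta\sigma'^2$. Hence $\|\omega'\|_s\le\theta^{1/2}\sigma'$ and $\|f'\|_s\le\theta^{1/2}\sigma'^2$.

Finally, $[y]_d+[z]_s\lesssim\sigma'$, so $y+z$ extends by zero with $C^{1,1}$ norm $\lesssim\sigma'$. Off $U$ we have $u'^*\euc=g_k=g_{k+1}$.
\end{proof}

\section{Convergence}\label{sec:conv}

\begin{lemma}\label{lm:start}
If $\lambda_0$ is large, there is a fresh configuration of order $0$ with domain $S$.
\end{lemma}

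\begin{proof}
Let $\rho=\theta^3$. By Nash's theorem \cite{N1}, the continuous metric $g-\rho^2\gamma$ has a $C^1$ isometric immersion in $\R^N$. Mollifying it gives a smooth map $\bar u$, independent of $\lambda_0$, with
\[
|g-\rho^2\gamma-\bar u^*\euc|\le\theta\rho^2 .
\]
Let $s=\rho/\sigma_0$ and $\ell=s/\theta$. For large $\lambda_0$, any given finite number of the bounds $\nabla^2\bar u=O(\rho/\ell;\ell)$ hold with constant one. Lemma~\ref{lm:twist} with $E=\rho^2\gamma$ then gives a map $u$ that is $(\sigma_0,s)$-free with constant $C_*$. By \eqref{eq:small}, $t_0\le\eps s$.

Let $\omega=X_0-\calS_sX_0$. Then $[\omega]_s\lesssim\lambda_0=\theta^{14}\sigma_0$, and
\[
g_0-u^*\euc=\calD\omega+F+O(\theta\rho^2;s),\qquad F=A_0+\calD\calS_sX_0-\rho^2\gamma-\bar u^*\euc .
\]
For large $\lambda_0$,
\[
|F|\le|g_0-g|+|\calD\omega|+\theta\rho^2\lesssim\theta\rho^2,\qquad
|\nabla^2F|\lesssim\lambda_0^2+\lambda_0/s\lesssim\theta\sigma_0^2 .
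\]
By interpolation, $[F]_s\lesssim\theta\sigma_0^2$.
\end{proof}

\begin{proposition}\label{pr:final}
Let $m\le p<\infty$, and let $g$ be a continuous metric with a decomposition as in Lemma~\ref{lm:dec}. Then $g$ has a $W^{2,p}$ isometric immersion in $\R^N$, and a bi-Lipschitz $W^{2,p}$ isometric embedding in $\R^{N+2m}$.
\end{proposition}

\begin{proof}
Start from Lemma~\ref{lm:start}, and apply Propositions~\ref{pr:corr} and~\ref{pr:renew} alternately. We obtain fresh configurations of all orders $k$, with maps $u_k$ and decreasing domains $U_k$, such that
\[
\sigma_{k+1}^p|U_{k+1}|\le\theta^{-6p}\sigma_k^p|O_k|+\tfrac12\sigma_k^p|U_k| .
\]
By Proposition~\ref{pr:Ok}, $\sum\sigma_k^p|U_k|<\infty$. The $U_k$ are nested and the $\sigma_k$ grow geometrically, so $\sum\sigma_{k+1}1_{U_k}\in L^p$. The derivatives of $u_{k+1}-u_k$ of order at most two are bounded a.e.\ by $C\sigma_{k+1}1_{U_k}$. Hence $u_k$ converges in $W^{2,p}$ to a map $u$.

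Almost everywhere off $U_k$ we have $du=du_k$, and so $u^*\euc=g_k=g$. Since $|U_k|\to0$, the map $u$ is an isometric immersion.

For the embedding, let $\iota:S\to\R^{2m}$ be the inclusion and let $\delta>0$ be small. The metric $g-\delta^2\gamma$ satisfies the same hypotheses. If $u$ realizes it, then $(u,\delta\iota)$ is a bi-Lipschitz embedding that realizes $g$.
\end{proof}

Together with Lemma~\ref{lm:dec}, this completes the proof of Theorem~\ref{th:main}.

\section{Examples}

\subsection{Bounded curvature}

The metrics in the next statement satisfy condition (b) for every finite $p$.

\begin{corollary}
Every $C^{1,1}$ metric on a closed $m$-manifold has a $W^{2,p}$ isometric embedding in $\R^{N+2m}$ for each $p<\infty$. The same holds for every metric with bounded curvature that belongs to $W^{1,p}$ for all $p<\infty$.
\end{corollary}

\subsection{Surfaces of finite bending energy}

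In an isothermal chart, the metric $g=e^{2\phi}|dx|^2$ has curvature form $-\Delta\phi\,dx$. The necessity of the following condition is due to M\"uller and \v{S}ver\'ak \cite{MS}.

\begin{corollary}
Let $g$ be a conformal metric on a closed Riemann surface, with $\phi$ locally bounded in each isothermal chart. Then $g$ has a $W^{2,2}$ isometric immersion in some Euclidean space if and only if $\Delta\phi\in\hh^1_{\rm loc}$ in each such chart. In that case it has a $W^{2,2}$ isometric embedding in $\R^{84}$.

The condition holds if the curvature is in $L\log L$. If the curvature is bounded below, it holds only in that case.
\end{corollary}

\begin{proof}
Given an immersion $u$, the fields $e_i=e^{-\phi}\partial_iu$ form an orthonormal $W^{1,2}$ frame, and
\[
-\Delta\phi=\partial_1e_1\cdot\partial_2e_2-\partial_2e_1\cdot\partial_1e_2 .
\]
This is in $\hh^1_{\rm loc}$ by \cite{CLMS}.

Conversely, let $\Delta\phi\in\hh^1_{\rm loc}$, and let $\varphi$ be the product of $\phi$ with a cutoff. Since $D\phi\in L^{3/2}_{\rm loc}$, we have $(1-\Delta)\varphi\in\hh^1$. So the derivatives of $\varphi$ of order at most two are in $\hh^1$. Hence $\varphi\in W^{2,1}\subset C^0\cap W^{1,2}$, and $\varphi$ satisfies \eqref{eq:point} with some $H\in L^1$. We also have
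\[
|\varphi(x)-\varphi(y)|\le|x-y|\,(H_1(x)+H_1(y)),\qquad H_1=CM|D\varphi|\in L^2 .
\]
By Taylor's formula, $e^{2\varphi}-1$ satisfies \eqref{eq:point} with $C(H+H_1^2)\in L^1$ in place of $H$. Thus $g$ itself has a majorant in $L^1$. Proposition~\ref{pr:final} applies with $A=g$ and $X=0$.

The last two assertions follow from Stein's theorem \cite{St2}: functions locally in $L\log L$ have locally integrable maximal functions, and for nonnegative functions the converse holds.
\end{proof}

\subsection{Sums of Jacobians}

Every function in the Hardy space, or in $L^b$ with $1<b<\infty$, is the sum of an infinite series of Jacobians \cite{CLMS,Hy}. On the two-dimensional torus, a fixed finite number of terms suffices.

\begin{corollary}
Let $1\le b<\infty$, and let $f\in\hh^b_{\rm loc}(\T^2)$ have mean zero. Then $f=\sum_{\alpha=1}^{80}\det D^2u^\alpha$ for some $u^\alpha\in W^{2,2b}(\T^2)$.
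\end{corollary}

\begin{proof}
Solve $-\Delta\psi=2f$. The solution is in $W^{2,b}\subset C^0\cap W^{1,2b}$, and after adding a constant it is positive. The metric $g=\psi|dx|^2$ has $(\inc g)_{1212}=2f$. Apply Lemma~\ref{lm:dec} and Proposition~\ref{pr:final} with $p=2b$, and then use \eqref{eq:gauss}.
\end{proof}

\subsection{Small exponents}

Some lower bound on $p$ in terms of $m$ is needed.

\begin{proposition}
Let $2\le p<m-1$. There is a continuous metric on $\T^m$ that satisfies condition (b) of Theorem~\ref{th:main} and has no $W^{2,2}$ isometric immersion in any Euclidean space.
\end{proposition}

\begin{proof}
Write $x=(x_1,x')$, and fix $c\in(p,m-1)$. For $j\ge1$, let $\phi_j(x')\ge0$ be a sum of disjoint smooth bumps of height $2^{-j-1}$, centered at the points of $8^{-j}\mathbb{Z}^{m-1}$. Since $c<m-1$, the bumps can be made so narrow that $\phi_j$ has norm at most $2^{-j}$ in $W^{1,c}\cap W^{2,c/2}$, and has support of measure at most $2^{-j-1}$. Let $\phi=\sum\phi_j$. Then $g=(1-\phi)|dx|^2$ is continuous and satisfies (b).

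Let $u$ be a $W^{2,2}$ isometric immersion of $g$. On the lines in the $x_1$ direction through the centers of the bumps of $\phi_j$, its Lipschitz constant is at most $1-2^{-j-2}$. Every point is within $C8^{-j}$ of such a line. Take $L=C'4^{-j}$ with $C'$ large, and let $e_1$ be the first coordinate vector. Then for all $x$,
\[
|u(x+Le_1)-u(x)|\le L(1-2^{-j-2})+C8^{-j}\le L(1-2^{-j-3}).
\]
On almost every line where $\phi=0$ we have $|\partial_1u|=1$. So $\partial_1u$ has variance at least $2^{-j-3}$ on each segment of length $L$ of such a line. These lines fill at least half of the torus. Poincar\'e's inequality gives
\[
\int|\partial_{11}u|^2\gtrsim2^{-j}L^{-2}\gtrsim8^j
\]
for every $j$, a contradiction.
\end{proof}

\section{Discussion}

In large codimension and for $p\ge m$, the existence of a $W^{2,p}$ isometric immersion is decided by a local condition on the curvature. For continuous metrics on surfaces, this answers the finite bending question of \cite{KS} in large codimension. The restriction to closed manifolds is inessential. Condition (b) is linear in $g$ and is preserved by smooth cutoffs, so the theorem applies to every compact subset of a manifold on which (b) holds.

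Several matters are not settled here.

\begin{itemize}
\item For $p\ge2$, the characterization holds when $p\ge m$ and fails when $p<m-1$. Our arguments do not cover $m-1\le p<m$. The counterexample uses shortened lines, and Lemma~\ref{lm:boost} concentrates slack only on sets that are sparser than lines. This suggests that the threshold is $m-1$.

\item We made no attempt to minimize $N$. Smooth closed surfaces can be isometrically immersed in $\R^4$ \cite{OB}. What is the least dimension in which all metrics on surfaces with curvature in the Hardy space have $W^{2,2}$ isometric immersions?

\item The Gauss equation bounds the Hardy norm of the curvature by the bending energy, up to lower-order terms. A quantitative converse would determine the least bending energy of a surface in large codimension, up to constants, from its curvature.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{FJM} G. Friesecke, R. D. James and S. M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. \emph{Comm. Pure Appl. Math.} 55 (2002).

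\bibitem{LP} M. Lewicka and M. R. Pakzad. Scaling laws for non-Euclidean plates and the $W^{2,2}$ isometric immersions of Riemannian metrics. \emph{ESAIM Control Optim. Calc. Var.} 17 (2011).

\bibitem{KS} R. Kupferman and J. P. Solomon. A Riemannian approach to reduced plate, shell, and rod theories. \emph{J. Funct. Anal.} 266 (2014).

\bibitem{N1} J. Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.} 60 (1954).

\bibitem{Ka} A. K\"all\'en. Isometric embedding of a smooth compact manifold with a metric of low regularity. \emph{Ark. Mat.} 16 (1978).

\bibitem{Le} M. Lewicka. Full flexibility of isometric immersions of metrics with low H\"older regularity in Poznyak theorem's dimension. arXiv:2511.16305.

\bibitem{LL} M. Lewicka and H. Li. Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films. arXiv:2607.15838.

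\bibitem{N2} J. Nash. The imbedding problem for Riemannian manifolds. \emph{Ann. of Math.} 63 (1956).

\bibitem{Ja} H. Jacobowitz. Implicit function theorems and isometric embeddings. \emph{Ann. of Math.} 95 (1972).

\bibitem{Gu} M. G\"unther. On the perturbation problem associated to isometric embeddings of Riemannian manifolds. \emph{Ann. Global Anal. Geom.} 7 (1989).

\bibitem{To} T. Toro. Surfaces with generalized second fundamental form in $L^2$ are Lipschitz manifolds. \emph{J. Differential Geom.} 39 (1994).

\bibitem{MS} S. M\"uller and V. \v{S}ver\'ak. On surfaces of finite total curvature. \emph{J. Differential Geom.} 42 (1995).

\bibitem{CL} G.-Q. G. Chen and S. Li. Global weak rigidity of the Gauss--Codazzi--Ricci equations and isometric immersions of Riemannian manifolds with lower regularity. arXiv:1607.06862.

\bibitem{Li} S. Li. Existence of semiglobal $W^{2,p}$-isometric immersions for negatively curved surface metrics with unbounded second fundamental form. arXiv:2607.18792.

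\bibitem{Liu} F.-C. Liu. A Luzin type property of Sobolev functions. \emph{Indiana Univ. Math. J.} 26 (1977).

\bibitem{Al} G. Alberti. A Lusin type theorem for gradients. \emph{J. Funct. Anal.} 100 (1991).

\bibitem{CS} W. Cao and L. Sz\'ekelyhidi Jr. Global Nash--Kuiper theorem for compact manifolds. arXiv:1906.08608.

\bibitem{OA} OpenAI. A smooth metric with no local isometric immersion into three-space. Preprint, 2026, github.com/openai/math.

\bibitem{Go} D. Goldberg. A local version of real Hardy spaces. \emph{Duke Math. J.} 46 (1979).

\bibitem{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes. Compensated compactness and Hardy spaces. \emph{J. Math. Pures Appl.} 72 (1993).

\bibitem{Mi} A. Miyachi. Hardy--Sobolev spaces and maximal functions. \emph{J. Math. Soc. Japan} 42 (1990).

\bibitem{St} E. M. Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

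\bibitem{St2} E. M. Stein. Note on the class $L\log L$. \emph{Studia Math.} 32 (1969).

\bibitem{Hy} T. Hyt\"onen. The $L^p$-to-$L^q$ boundedness of commutators with applications to the Jacobian operator. \emph{J. Math. Pures Appl.} 156 (2021).

\bibitem{OB} OpenAI. Smooth isometric immersions of closed surfaces into Euclidean four-space. Preprint, 2026, github.com/openai/math.

\end{thebibliography}

\end{document}
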